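\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\tb}{2^{O(\sqrt{\log n\log\log n})}}
\newcommand{\link}{\mathrm{link}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\op}[1]{\textup{\texttt{#1}}}

\title{Testing Minors of a Dynamic Graph in Subpolynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a data structure that tests whether a graph subject to edge insertions and deletions contains a fixed graph $H$ as a minor.
Its answers are always correct, and its expected amortized update time is $\tb=n^{o(1)}$.
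To our knowledge, the fastest method known for general $H$ was to recompute the answer after each update.

As a consequence, membership in every minor-closed class of graphs can be maintained in subpolynomial time.
On planar graphs, and on all graphs that exclude a fixed minor, the data structure also answers $k$-disjoint paths queries within the same bound, for every fixed $k$.
\end{abstract}

\section{Introduction}
A minor of a graph is a graph that can be obtained from one of its subgraphs by contracting edges.
Many natural properties are inherited by minors, for example being planar, being embeddable in a given surface, or having a linkless embedding in $\mathbb{R}^3$.
Robertson and Seymour proved that each such property is characterized by finitely many excluded minors~\cite{RS04}, and that the presence of a fixed minor can be tested in cubic time~\cite{RS95}.
Their algorithm also solves the $k$-disjoint paths problem.
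The running time has since been reduced to quadratic~\cite{KKR12} and then to almost linear~\cite{KPS24}.

Much less is known when the graph changes over time.
Planarity can be maintained under edge insertions and deletions in polylogarithmic time~\cite{HR20}.
So can every minor-closed property that forces bounded treewidth~\cite{Kor25}.
The first result works with a plane embedding and the second with a tree decomposition of small width, and a general minor-closed class provides neither.
For instance, we are not aware of any published sublinear bound for maintaining whether a graph has a linkless embedding, or for answering $k$-disjoint paths queries in a dynamic planar graph.
This leaves the question whether \emph{every} minor-closed property can be maintained in subpolynomial time.

\paragraph{Our Results.}
We answer this question in the affirmative.
For every fixed graph $H$, we maintain whether $H$ is a minor of an arbitrary fully dynamic $n$-vertex graph in
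\[\tb\]
expected amortized time per update.
The same bound follows for membership in any minor-closed class.
If the graph excludes a fixed minor at all times, we also answer rooted minor queries within this bound.
In particular, we can decide whether $k$ pairs of vertices, given with the query, can be joined by disjoint paths.
Randomness affects only the running time.
The precise statements are in Sections~\ref{sec:interface} and~\ref{sec:applications}.

We do not reach polylogarithmic time, so the specialized data structures for planarity and bounded treewidth remain faster in their own domains.
Our queries decide whether a minor exists and do not list its branch sets.
The hidden constants depend on $H$ and are not explicit.

\paragraph{Related work.}
Galil, Italiano and Sarnak~\cite{GIS99} maintained planarity in $O(n^{2/3})$ time by replacing the pieces of a separator decomposition with small certificates.
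Eppstein, Galil, Italiano and Spencer~\cite{EGIS96} applied this idea recursively and obtained $O(\sqrt n)$ amortized time.
Holm and Rotenberg~\cite{HR20} reached $O(\log^3 n)$ by a different method.
A lower bound of $\Omega(\log n)$ holds already for planarity~\cite{PD06}.

If $H$ is planar, then $H$-minor-free graphs have bounded treewidth.
This case was solved in subpolynomial amortized time by Korhonen et al.~\cite{KMNPS23} and in logarithmic amortized time by Korhonen~\cite{Kor25}.
For general $H$, one can run the static $n^{1+o(1)}$-time algorithm of Korhonen, Pilipczuk and Stamoulis~\cite{KPS24} after every update.

Baste, Sau and Thilikos~\cite{BST23} proved that a minor-free graph with $b$ boundary vertices behaves, with respect to small minors, like a graph of size $O(b)$.
They used this to bound the tables of a dynamic program, and we use it as our source of certificates.
Periodically rebuilt hierarchies of vertex sparsifiers have given subpolynomial update times for other problems, such as small edge cuts~\cite{JS21}; see also~\cite{CGHPS20}.

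\paragraph{Our Techniques.}
We start from the scheme that Holm, Italiano, Karczmarz, {\L}\k{a}cki, Rotenberg and Sankowski~\cite{HIKLRS17} designed for maintaining a planar graph under contractions.
They use several levels of $r$-divisions, tabulate the smallest pieces, and let the levels interact only through boundary vertices.
The interaction is cheap because contractions can create only linearly many adjacencies among those vertices.
In their problem the user chooses the contractions.
In ours the data structure chooses them, so that all small minors survive.
We divide the graph into pieces, contract each piece to a size linear in its boundary, and repeat on the resulting graph.
The last graph is small enough to be examined from scratch.

To update an edge, we undo the contraction of the pieces that contain it or its ends.
This forces us to undo the pieces on the next level that used their output, and so on.
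The difficulty is to keep this cascade small.
With pieces of boundary size $b$, one level shrinks the graph by a factor of about $b$.
But the $O(b)$ elements of a contracted piece may be scattered over $\Theta(b)$ pieces of the next level.
The cascade then grows as fast as the graph shrinks, and the update time is polynomial.

Our main technical contribution is a division that avoids this scattering (Lemma~\ref{lem:division}).
We are given a minor-free graph together with almost disjoint trees of size at most $s$, which span the contracted pieces of the earlier levels.
We construct a random division whose pieces have $s\cdot\mathrm{polylog}\,n$ boundary vertices each, and whose total boundary is smaller than the graph by a factor of $s/\mathrm{polylog}\,n$.
\emph{Every} given tree meets only $O(1)$ pieces in expectation.
Thus, per level, the cascade grows by a constant factor and the trees grow by a polylogarithmic factor.
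Balancing these losses against the number of levels gives our bound.

The division is built from balanced cuts that rarely cut the trees.
We prove that they exist by showing that otherwise a multicommodity flow would yield a clique minor.
This way of finding separators is due to Biswal, Lee and Rao~\cite{BLR10}, and was extended to families of connected regions by Matou\v{s}ek~\cite{Mat14} and Lee~\cite{Lee17}.
We pass from weighted cuts to random cuts by multiplicative weights, as in R\"acke~\cite{Rac08}.
The levels are rebuilt on a schedule in the style of Bentley and Saxe~\cite{BS80}.

\paragraph{Organization of the Paper.}
Section~\ref{sec:prelim} fixes the notation and states the known results that we use.
Section~\ref{sec:interface} lists the supported operations, and Section~\ref{sec:applications} derives the applications.
The data structure is constructed and analyzed in Section~\ref{sec:main}.
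Two lemmas from the preliminaries are proved in Appendix~\ref{app:omitted}.

\section{Preliminaries}\label{sec:prelim}
We fix integers $k\geq 1$ and $h>\max(k,3)$, and put $d=k(h+2k+1)$.
Here $K_h$ is the excluded minor and $k$ bounds the size of a query.
All hidden constants may depend on $h$ and $k$.
We work on a word RAM, logarithms are binary, and $n$ is assumed to exceed a suitable constant.

Input graphs are simple.
Auxiliary graphs may have parallel edges, which we ignore when speaking of minors.
There is an integer $a\geq 1$ such that a simple $K_h$-minor-free graph with $N$ vertices has at most $aN$ edges~\cite{Mad67}.

\paragraph{Faithful minors.}
A \emph{model} of $H$ in $P$ assigns disjoint nonempty connected \emph{branch sets} $\eta(v)\subseteq V(P)$ to the vertices of $H$, so that adjacent vertices receive adjacent sets.
For $B\subseteq V(H)\cap V(P)$, we call $H$ a \emph{$B$-minor} of $P$ if it has a model with $b\in\eta(b)$ for all $b\in B$.

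A $B$-minor $P'$ of $P$ is \emph{faithful} if the following holds for every graph $Q$ that shares only vertices of $B$ with $P$ and with $P'$: each minor of $P\cup Q$ with at most $d$ vertices is also a minor of $P'\cup Q$.
The next fact is immediate from this definition.

\begin{fact}\label{fac:faithful}
Let $P'$ be a faithful $B$-minor of $P$.
\begin{enumerate}[label=(\roman*),nosep]
\item A faithful $B$-minor of $P'$ is a faithful $B$-minor of $P$.
\item A $B$-minor of $P$ that has $P'$ as a $B$-minor is faithful.
\item If $Q$ is as above, $X\subseteq V(P\cup Q)$ and $X\cap V(P)\subseteq B$, then $P'\cup Q$ is a faithful $X$-minor of $P\cup Q$.
\end{enumerate}
\end{fact}

Prescribed vertices can be encoded by cliques.
For $B=\{b_1,\dots,b_t\}\subseteq V(P)$, let $P^*$ be obtained from $P$ by adding, for each $i$, a clique on $b_i$ and $h+t+i-1$ new vertices.

\begin{lemma}\label{lem:gadget}
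Let $H$ and $P$ be $K_h$-minor-free graphs containing $B$.
Then $H$ is a $B$-minor of $P$ if and only if $H^*$ is a minor of $P^*$.
\end{lemma}

\begin{lemma}\label{lem:linear}
There is a constant $c$ such that every $K_h$-minor-free graph $P$ has, for every $B\subseteq V(P)$, a faithful $B$-minor with at most $c(|B|+1)$ vertices.
\end{lemma}

Lemma~\ref{lem:linear} is essentially the theorem of Baste, Sau and Thilikos~\cite{BST23}, except that their small graph is not required to be a minor of $P$.
In the appendix we derive our version from their irrelevant vertex theorem.

\paragraph{Elements and pieces.}
The \emph{elements} of a graph $G$ are its vertices and edges, and $\|G\|$ is their number.
They are the \emph{nodes} of the incidence graph $I(G)$, in which each edge of $G$ is adjacent to its two ends.
The graph $I(G)$ is simple.
Since $h\geq4$, it is $K_h$-minor-free whenever $G$ is.

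A \emph{piece} is any set $U$ of elements.
Connectivity and components of a piece refer to $I(G)$.
We write $G\langle U\rangle$ for the subgraph formed by $U$ and the ends of the edges in $U$.
The \emph{boundary} $\partial U$ consists of those vertices of $G\langle U\rangle$ that lie outside $U$ or are incident with an edge outside $U$.
Note that $\partial(U_1\cup U_2)\subseteq\partial U_1\cup\partial U_2$.

\paragraph{Divisions and cuts.}
The following lemma is Frederickson's construction of an $r$-division~\cite{Fre87}, run with the $O(\sqrt N)$-size separators of minor-free graphs~\cite{AST90}, which can be found in linear time~\cite{BKLLM26}.

\begin{lemma}[\cite{AST90,BKLLM26,Fre87}]\label{lem:rdiv}
Let $r$ be at least a suitable constant.
In $O(N\log N)$ time, a simple $K_h$-minor-free graph with $N$ vertices can be written as a union of $O(1+N/r)$ edge-disjoint subgraphs, called \emph{parts}, with at most $r$ vertices each.
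The number of vertices that a part shares with other parts, summed over all parts, is $O(N/\sqrt r)$.
\end{lemma}

A \emph{path} in a hypergraph is a sequence $e_0,f_1,e_1,\dots,f_t,e_t$ of distinct nodes $e_i$ and distinct hyperedges $f_i$ with $e_{i-1},e_i\in f_i$.
A set $S$ of nodes \emph{cuts} a hyperedge that has nodes both inside and outside $S$.
The next lemma is the Leighton--Rao theorem for directed product multicommodity flows.
It is applied to the network in which each hyperedge is an arc of capacity equal to its cost, which each of its nodes can enter and leave through arcs of infinite capacity.

\begin{lemma}[\cite{LR99}]\label{lem:LR}
Consider a hypergraph with $m\geq2$ nodes and nonnegative hyperedge costs, a probability distribution $\nu$ on its nodes, and $\Phi>0$.
At least one of the following holds.
\begin{enumerate}[label=(\roman*),nosep]
\item There is a random path whose ends are independent samples from $\nu$ and which uses each hyperedge $f$ with probability at most $\mathrm{cost}(f)/\Phi$.
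\item One can find in polynomial time a set $S$ with $0<\nu(S)\leq 1/2$ that cuts hyperedges of total cost $O(\nu(S)\,\Phi\log m)$.
\end{enumerate}
\end{lemma}

\section{The Data Structure Interface}\label{sec:interface}
The data structure stores a simple graph $G$ on a fixed set of $n$ vertices.
The user guarantees that $G$ is $K_h$-minor-free at all times.
We show in Section~\ref{sec:applications} that this guarantee is not needed for minor testing.
There are four operations.
\begin{itemize}
\item $\op{init}(G)$: build the data structure for $G$.
\item $\op{insert}(u,v)$: add the edge $uv$.
\item $\op{delete}(u,v)$: remove the edge $uv$.
\item $\op{minor}(H,X)$, for a graph $H$ with at most $k$ vertices and $X\subseteq V(H)\cap V(G)$: decide whether $H$ is an $X$-minor of $G$.
\end{itemize}

\begin{theorem}\label{thm:main}
For all fixed $h$ and $k$, there is a randomized data structure that executes $\op{init}$ and any $t$ further operations in $(n+t)\cdot\tb$ expected time.
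All its answers are correct.
\end{theorem}

The answers are determined by the input and reveal nothing about the random bits.
Hence the bound also holds when the user chooses each operation after seeing the earlier answers.

\section{Applications}\label{sec:applications}
\paragraph{Minor Testing in Arbitrary Graphs.}
To handle graphs that contain large clique minors, we postpone insertions, as is done in dynamic planarity testing~\cite{EGIS96}.

\begin{theorem}\label{thm:minor}
For every fixed graph $H$, one can maintain whether $H$ is a minor of an initially edgeless $n$-vertex graph $G$ under $t$ arbitrary edge insertions and deletions in $(n+t)\cdot\tb$ expected total time.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:main} with $k=|V(H)|$ and $h=k+3$ to a spanning subgraph $G'$ of $G$.
The other edges of $G$ wait in a list.
An inserted edge is appended to the list, and a deleted edge is removed from the list or from $G'$.
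After each update, as long as the list is nonempty and $\op{minor}(H,\emptyset)$ is false, we move one edge from the list to $G'$.

When this loop ends, either $G'=G$ or $H$ is a minor of $G'$.
So the answer for $G'$ is the answer for $G$.
At all times $G'$ is edgeless or is a subgraph of an $H$-minor-free graph plus one edge, and hence it is $K_h$-minor-free.
Each insertion causes at most one move, so we perform $O(t)$ operations.
\end{proof}

Running one copy for each of the finitely many excluded minors of a class~\cite{RS04}, we get the following.

\begin{corollary}
Membership of a fully dynamic graph in any fixed minor-closed class can be maintained within the bound of Theorem~\ref{thm:minor}.
\end{corollary}

This covers embeddability in a fixed surface, linkless and knotless embeddability, and being planar after the removal of a fixed number of vertices.

\paragraph{Disjoint Paths.}
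Our second application concerns queries with prescribed vertices.

\begin{theorem}
Fix $h$ and $\ell$, and let $G$ be a fully dynamic graph that is always $K_h$-minor-free.
Within the bound of Theorem~\ref{thm:main}, one can answer the following queries: given distinct vertices $s_1,t_1,\dots,s_\ell,t_\ell$, are there $\ell$ vertex-disjoint paths, the $i$-th of which joins $s_i$ to $t_i$?
\end{theorem}
\begin{proof}
Take $k=2\ell$ and increase $h$ if necessary.
Let $H$ be the matching with edges $s_it_i$.
The paths exist exactly when $H$ is a $V(H)$-minor of $G$.
\end{proof}

\section{Maintaining a Minor-Free Graph Under Edge Updates}\label{sec:main}
This section contains the proof of Theorem~\ref{thm:main}.
In Sections~\ref{sec:contract}--\ref{sec:division}, $G$ denotes a static $K_h$-minor-free graph with $N=\|G\|=O(n)$.

\subsection{Contracting a Piece}\label{sec:contract}
We first make Lemma~\ref{lem:linear} algorithmic by tabulating parts of constant size.

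\begin{lemma}\label{lem:table}
Let $P$ be a subgraph of $G$ and $B\subseteq V(P)$.
A simple faithful $B$-minor of $P$ with $O(|B|+1)$ elements, together with its model, can be computed in $O(\|P\|\log n)$ time.
\end{lemma}
\begin{proof}
Discard parallel edges and apply Lemma~\ref{lem:rdiv} with a large constant $r$.
For a part $P_i$, let $B_i$ consist of its shared vertices and its vertices in $B$.
Up to isomorphism there are $O(1)$ pairs $(P_i,B_i)$, so a fixed table gives the minor of Lemma~\ref{lem:linear} for each of them.
We substitute these minors one by one.
By Fact~\ref{fac:faithful}, the result is a faithful $B$-minor of $P$.
If $r$ is large enough, its number of vertices is at most
\[\sum_i c(|B_i|+1)\leq c|B|+O\bigl(1+|V(P)|/\sqrt r\bigr)\leq O(|B|+1)+|V(P)|/4.\]
We repeat this $O(\log n)$ times and compose the models.
\end{proof}

We need a version that also preserves connectivity and does not disturb the rest of the graph.

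\begin{lemma}\label{lem:contract}
Let $U$ be a piece and $B=\partial U$.
In $O(|U|\log n)$ time we can replace $U$ by a piece $U'$ such that:
\begin{enumerate}[label=(\roman*),nosep]
\item the graph formed by $U'$ and the ends of its edges is a faithful $B$-minor of $G\langle U\rangle$;
\item $U'\cap B=U\cap B$, and the ends of edges of $U'$ that lie outside $U'$ are exactly the vertices of $B\setminus U$;
\item $|U'|\leq|U|$ and $|U'|=O(|B|+1)$;
\item if $U$ is connected, then $U'$ is connected or empty; if $U\cup\{v\}$ is connected for a vertex $v\notin U$, then so is $U'\cup\{v\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P=G\langle U\rangle$, and let $M$ and $\eta$ be the minor and the model given by Lemma~\ref{lem:table}.
For each edge of $M$, fix one edge of $P$ that realizes it.
We choose disjoint connected sets of vertices of $U$, called \emph{seeds}.
For $v\in V(M)$ outside $B\setminus U$, the set $\eta(v)$ is a seed.
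For $b\in B\setminus U$, each component of $P[\eta(b)]-b$ that contains an end of a fixed edge is a seed.
Finally, for each $b\in B\setminus U$ we pick a component of $U$ that has an edge at $b$.
If this component contains a vertex but no seed, one of its vertices becomes a seed.
There are $O(|B|+1)$ seeds, and the vertices of $B\cap U$ lie in distinct seeds.

Delete the components of $U$ that contain a vertex but no seed.
By a graph search, grow the seeds into a partition of the remaining vertices of $U$ into connected sets.
Contract each set, and name the result after its vertex of $B$ if it has one.
Remove loops and keep one edge from each class of parallel edges.
This defines $U'$, whose elements outside $B$ receive fresh names.

The resulting graph is a $B$-minor of $P$ and has $M$ as a $B$-minor, so Fact~\ref{fac:faithful}(ii) gives~(i).
It is simple and has $O(|B|+1)$ vertices, which gives~(iii).
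The choice of the seeds gives~(ii).
For~(iv), note that we only deleted whole components, contracted edges inside components, and removed loops and duplicate edges.
\end{proof}

We call this replacement \emph{contracting} $U$.
By~(ii), the edges of $U$ and of $U'$ have the same outside ends.
This yields the following.

\begin{fact}\label{fac:local}
Contracting $U$, or undoing this contraction, does not change the boundary of any piece disjoint from $U\cup U'$.
Moreover, $\partial U'=\partial U$.
\end{fact}

\subsection{Cuts That Spare Given Trees}\label{sec:split}
An \emph{$s$-system} in $G$ is a family of rooted subtrees of $I(G)$ with the following properties:
\begin{itemize}[nosep]
\item each tree has at most $s$ nodes, and its root is a vertex of $G$;
\item each element is a non-root node of at most one tree;
\item each vertex belongs to at most $\log n$ trees.
\end{itemize}
By the \emph{vertices} and \emph{edges} of a tree $T$ we mean those of its nodes that are vertices and edges of $G$.
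Each edge of $G$ belongs to at most one tree.
For a vertex $v$ of $T$, the \emph{link} $\link(T,v)$ is the set of neighbors of $v$ in $T$.
It is a set of edges of $G$ incident with $v$.

Fix an $s$-system and a set $F$ of $m\geq2$ edges.
For a bipartition $(F_1,F_2)$ of $F$, the \emph{order} is the number of vertices incident with both $F_1$ and $F_2$, and $\cut(T)$ is the number of links of $T$ that meet both $F_1$ and $F_2$.
Let $Z$ be a multiset of edges of $F$ with multiplicities at most $2$.
The bipartition is \emph{balanced} if each side contains at most $\frac34|Z|$ members of $Z$.

\begin{lemma}\label{lem:weighted}
Give the trees costs $y_T\geq0$ of total at most $Y$, and let $\Phi=\lceil 30h^4\sqrt{m+sY\log n}\,\rceil$.
If $|Z|\geq2\Phi$, then we can find in polynomial time a balanced bipartition whose order plus $\sum_T y_T\cut(T)$ is $O(\Phi\log n)$.
\end{lemma}
\begin{proof}
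We define a hypergraph on the node set $F$.
For each vertex $v$ incident with $F$, it has a \emph{star} of cost $1$, consisting of the edges of $F$ at $v$.
For each link of a tree $T$ that meets $F$, it has the restriction of this link to $F$, with cost $y_T$.
We have to bound the total cost of the hyperedges cut by $F_1$.

Let $\nu$ be the uniform distribution on a sub-multiset $Z'$ of $Z$ with $|Z'|>\frac34|Z|$.
Then $\nu(e)\leq2/\Phi$ for every $e$.
We show below that case~(i) of Lemma~\ref{lem:LR} is impossible for $\nu$.
This implies the lemma.
Start with $Z'=Z$, and while $|Z'|>\frac34|Z|$, take a set $S$ from case~(ii) and remove its members from $Z'$.
Let $F_1$ be the union of these sets.
It contains between $\frac14|Z|$ and $\frac34|Z|$ members of $Z$.
A hyperedge cut by $F_1$ is cut by one of the sets $S$, and the values $\nu(S)$ sum to at most $1$.

Suppose then that the random path $e_0,f_1,e_1,\dots,f_t,e_t$ of case~(i) exists.
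Let $v_i$ be the vertex that defines $f_i$.
The \emph{trace} of the path consists of $e_0$, $e_t$, all $v_i$, and those $e_i$ for which $v_i\neq v_{i+1}$.
It is connected in $I(G)$.
We bound the probability that two independent paths have intersecting traces.

With probability at most $12/\Phi$, one of the paths has $t=0$ or the two paths have a common end.
Otherwise, if the traces share an edge of $G$, then one trace contains both ends of this edge and the other contains at least one.
So it suffices to consider the event that the two paths use hyperedges defined by the same vertex.

A \emph{$T$-run} of a path is a maximal sequence of consecutive links of $T$.
Each edge belongs to at most one tree.
Hence a $T$-run either begins the path, at an edge of $T$, or follows the star of an end of an edge of $T$.
The expected number of $T$-runs is therefore at most
\begin{equation}\label{eq:runs}
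s\cdot 2/\Phi+2s\cdot 1/\Phi=4s/\Phi .
\end{equation}
There are four ways for the paths to meet at a vertex.
\begin{enumerate}
\item Both use its star. There are at most $2m$ stars, so the probability is at most $2m/\Phi^2$.
\item One uses its star and the other a link. A tree has at most $s$ links, so the probability is at most $2\sum_T s\cdot(1/\Phi)(y_T/\Phi)\leq 2sY/\Phi^2$.
\item They use links of different trees. Then the vertex is the root of one of them, say $T$, and there are at most $\log n$ choices for the other tree. By~\eqref{eq:runs}, the probability is at most $2\sum_T(y_T/\Phi)(4s/\Phi)\log n\leq 8sY\log n/\Phi^2$.
\item They use the same link of a tree $T$. The vertices of a $T$-run and the edges between them form a path in $T$. The highest node of this path is a vertex, because an edge has at most one child. If two paths in a rooted tree intersect, then the highest node of one lies on the other. So one of our two paths uses the link at the highest vertex of some $T$-run of the other. By~\eqref{eq:runs}, the probability is at most $2\sum_T(4s/\Phi)(y_T/\Phi)\leq 8sY/\Phi^2$.
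\end{enumerate}
In total, the traces intersect with probability at most $12/\Phi+18(m+sY\log n)/\Phi^2<h^{-4}$.

Now sample $x_i$ for $1\leq i\leq h$, and $z_{ij}=z_{ji}$ for $i<j$, independently from $\nu$.
For all $i\neq j$, independently sample a path conditioned on having ends $x_i$ and $z_{ij}$, and let $P_{ij}$ be a path of $I(G)$ from $x_i$ to $z_{ij}$ inside its trace.
If $i\neq i'$ and $\{i,j\}\neq\{i',j'\}$, then $P_{ij}$ and $P_{i'j'}$ come from independent copies of the random path.
There are fewer than $h^4$ such pairs, so for some outcome all of them are disjoint.

In this outcome $x_j\notin P_{ij}$, since $x_j$ lies on $P_{jl}$ for $l\notin\{i,j\}$.
For all $i<j$, truncate $P_{ji}$ just before it first meets $P_{ij}$.
The $h$ sets $\bigcup_j P_{ij}$ are now connected, disjoint and pairwise adjacent.
They form a model of $K_h$ in $I(G)$, a contradiction.
\end{proof}

Next we turn the bound on a weighted sum into a bound for each tree.
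From now on let
\[\Lambda=\lceil\log n\rceil^8,\qquad p=1/\lceil\log n\rceil^2 .\]

\begin{lemma}\label{lem:random}
If $|Z|\geq\Lambda(s+\sqrt m)$, then in time polynomial in $m$, $s$ and $\log n$ we can sample a balanced bipartition of order at most $\Lambda(s+\sqrt m)$ such that $\mathbb{E}[\cut(T)]\leq p$ for every tree $T$.
\end{lemma}
\begin{proof}
Only the at most $m$ trees with an edge in $F$ matter.
Let $Y=\lfloor\Lambda(s+\sqrt m)\rfloor$.
Then $m+sY\log n=O(Y^2/\log^7n)$.
So, for large $n$, Lemma~\ref{lem:weighted} applies and its bound is at most $pY/6$.
Given positive weights $w_T$ with sum $\Omega$, we use the costs $y_T=Yw_T/\Omega$.
This gives a balanced bipartition of order at most $Y$ with $\sum_Tw_T\cut(T)\leq p\,\Omega/6$.

Start with unit weights and repeat this step $J=\lceil 6s\ln m/p\rceil$ times.
After each round, multiply $w_T$ by $(1+1/s)^{\cut(T)}$.
As $\cut(T)\leq s$, this factor is at most $1+2\cut(T)/s$, so $\Omega$ grows by a factor of at most $1+p/(3s)$.
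If $x_T$ is the sum of $\cut(T)$ over all rounds, then
\[e^{x_T/(2s)}\leq(1+1/s)^{x_T}\leq m\,e^{pJ/(3s)} .\]
Hence $x_T\leq2s\ln m+\frac23pJ\leq pJ$.
We return the bipartition of a uniformly random round.
\end{proof}

\subsection{A Division That Respects the Trees}\label{sec:division}
We first bound the number of adjacencies between connected sets and a given set of nodes.
This plays the role of the bound on new edges between boundary vertices in~\cite{HIKLRS17}.
A graph is \emph{$g$-degenerate} if its vertices can be ordered so that each has at most $g$ earlier neighbors.
Such an order can be found in linear time.

\begin{lemma}\label{lem:sparse}
Let the nodes of $I(G)$ be partitioned into connected sets, called \emph{blocks}.
Let $\mathcal{A}$ be a set of blocks and $C$ a set of nodes.
For $A\in\mathcal{A}$, let $S_A\subseteq C\setminus A$ be a set of nodes adjacent to $A$.
\begin{enumerate}[label=(\roman*),nosep]
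\item We have $\sum_{A\in\mathcal{A}}|S_A|\leq4a(|\mathcal{A}|+|C|)$.
\item If $|S_A|\leq8a$ for all $A$, then the graph on $C$ obtained by making each $S_A$ a clique is $O(1)$-degenerate, and there are $O(|C|+1)$ distinct sets $S_A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Color each block red or blue, independently and uniformly.
For~(i), keep a pair $(A,v)$ with $v\in S_A$ if $A$ is red and the block of $v$ is blue.
This happens with probability $1/4$.
Contracting the red blocks shows that the kept pairs are the edges of a simple minor of $I(G)$ with at most $|\mathcal{A}|+|C|$ vertices.

For~(ii), let each red block $A$ with $|S_A|\geq2$ choose a uniformly random pair from $S_A$.
Keep the pair if both its nodes lie in blue blocks.
The kept pairs are the edges of a minor of $I(G)$ on $C$, and each edge of the graph in~(ii) is kept with probability at least $1/(8(8a)^2)$.
So every $C'\subseteq C$ spans $O(|C'|)$ edges of this graph, which is therefore $O(1)$-degenerate.
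Finally, a $g$-degenerate graph on $C$ has at most $2^g|C|+1$ cliques.
\end{proof}

A piece $U$ is \emph{light} if $|\partial U|\leq8a$.
A vertex $v\notin U$ is an \emph{anchor} of $U$ if $U\cup\{v\}$ is connected.
Given a partition into pieces, a \emph{break} of a tree is a node that has a child in a different piece.

\begin{lemma}\label{lem:division}
Let $2\Lambda\leq s\leq n$.
Given an $s$-system in $G$, in expected time $Ns^{O(1)}$ we can compute a random partition of the elements of $G$ into pieces with the following properties, of which the first three always hold.
\begin{enumerate}[label=(\roman*),nosep]
\item Each piece $U$ has $|U|=O(s^3)$ and $|\partial U|=O(\Lambda^2s)$.
\item We have $\sum_U(|\partial U|+1)=O(\Lambda^2N/s+1)$.
\item Each piece is light, is connected, or comes with an anchor. These anchors are distinct.
\item For each tree, the expected number of pieces it meets and the expected number of its breaks are $O(1)$.
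\end{enumerate}
\end{lemma}
\begin{proof}
We first partition the edges into sets called \emph{regions}, and then turn the regions into pieces.
For a set $F$ of edges, let $\sh(F)$ be the set of vertices incident with both $F$ and $E(G)\setminus F$.

\emph{Step 1: coarse regions.}
Apply Lemma~\ref{lem:rdiv} to $I(G)$ with $r=s^6$.
In this step only, regard each edge that belongs to no tree as a tree with one node.
If a tree contains a node shared by two parts, its edges form a region of their own.
This concerns $O((N/s^3)\cdot s\log n)$ edges.
Every other tree lies in a single part, and the edges of all such trees in one part form a region.
Now the edges of each tree lie in one region, each region has at most $s^6$ edges, and $\sum_F|\sh(F)|=O(N/s)$.

\emph{Step 2: splitting the regions.}
Let $\sigma=2\Lambda s$.
We split regions by Lemma~\ref{lem:random}, using fresh random bits each time, as long as one of two rules applies.
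\begin{itemize}
\item If $|F|>s^2$, we take $Z=F$. This is allowed, and the order is at most $2\Lambda|F|/s$, because $\Lambda(s+\sqrt{|F|})\leq2\Lambda|F|/s\leq|F|$.
\item If $|F|\leq s^2$ and $|\sh(F)|>16\sigma$, we put in $Z$ one edge of $F$ at each vertex of $\sh(F)$. The order is at most $\sigma$. Hence $|\sh(F_i)|\leq\frac34|\sh(F)|+\sigma\leq\frac{13}{16}|\sh(F)|$ for $i=1,2$, and $|\sh(F_1)|+|\sh(F_2)|\leq|\sh(F)|+2\sigma$.
\end{itemize}
The recursion has depth at most some $D=O(\log n)$.
There are at most $N$ splits, each taking time $s^{O(1)}$.

Let $W$ be the union of the sets $\sh(F)$ over the final regions.
The first rule increases $\sum_F|\sh(F)|$ by $O(\Lambda N/s)$ at each depth.
Once it is exhausted, every use of the second rule adds at most $\sigma$ vertices to $W$.
By the two inequalities above, it also decreases $\sum_F\max(0,|\sh(F)|-3\sigma)$ by at least $\sigma$.
Therefore
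\begin{equation}\label{eq:W}
|W|=O(D\Lambda N/s)=O(\Lambda^2N/s).
\end{equation}

The \emph{hubs} of a tree $T$ are its root and the vertices $v$ for which $\link(T,v)$ meets at least two final regions.
Let $\xi_i$ be one plus the sum of $\cut(T)$ over all splits in the first $i$ layers of the recursion.
A link that has been cut $j$ times meets $j+1$ regions.
Since $T$ is connected, its edges lie in at most $\xi_i$ regions after $i$ layers.
Thus $\mathbb{E}[\xi_{i+1}]\leq(1+p)\mathbb{E}[\xi_i]$, and the expected number of hubs of $T$ is at most $(1+p)^D\leq2$.

We also need every link to meet at most $\lambda=\lceil\log(4N)\rceil$ regions.
If a link is cut $\lambda$ times, then this happens within the first $\lambda D$ splits of regions that meet it.
Each of these splits cuts it with conditional probability at most $p$.
So the probability is at most $\binom{\lambda D}{\lambda}p^\lambda\leq(eDp)^\lambda\leq2^{-\lambda}$.
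There are at most $2N$ nonempty links, so all of them meet at most $\lambda$ regions with probability at least $1/2$.
We repeat Step~2 until this is the case.
The expected number of hubs of each tree is then at most $4$.

\emph{Step 3: blocks.}
Assign every edge to its region.
Assign a non-isolated vertex $v\notin W$ to the region of its edges.
If $v\in W$ is a non-root node of a tree $T$ and $\link(T,v)$ lies in one region, assign $v$ to that region.
The \emph{blocks} are the components of the sets of elements assigned to the same region, and the unassigned vertices as singletons.

A vertex outside $W$ is in the same block as all its edges.
So a block $A$ coming from a region $F$ has $|A|\leq3s^2$ and $\partial A\subseteq\sh(F)$.
A vertex of $T$ that is not a hub of $T$ is in the same block as all its neighbors in $T$.
This has two consequences:
\begin{enumerate}[label=(\alph*),nosep]
\item a node of $T$ with a child in another block is a hub or the parent of a hub;
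\item every block that meets $T$ contains a hub $v$ of $T$, or an edge of $\link(T,v)$ for such a hub.
\end{enumerate}

\emph{Step 4: merging around anchors.}
The link of a hub may still meet many blocks.
We merge blocks by letting each choose its first neighbor in a degeneracy order, similarly to the neighborhood covers of~\cite{GKS17}.
For a block $A$, let $S_A\subseteq W$ be the set of vertices $v\notin A$ such that $A$ meets some link at $v$.
By Lemma~\ref{lem:sparse}(i), the bipartite graph of the pairs $(A,v)$ with $v\in S_A$ is $8a$-degenerate.
Orient it with outdegrees at most $8a$, and let $S'_A$ be the set of out-neighbors of $A$.
Apply Lemma~\ref{lem:sparse}(ii) to the sets $S'_A$, and order $W$ so that each vertex has $O(1)$ earlier neighbors in the graph of that lemma.
Every block with $S'_A\neq\emptyset$ \emph{chooses} the first vertex of $S'_A$.

The blocks that choose $v$ form a piece $U_v$.
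This piece is connected if it contains $v$, and otherwise $v$ is its anchor.
Its blocks come from the at most $\lambda\log n$ regions that meet a link at $v$.
Hence $|U_v|\leq3s^2\lambda\log n$ and $|\partial U_v|\leq16\sigma\lambda\log n$.

Consider the blocks that meet a link at a vertex $v$.
At most one of them contains $v$, and at most $8a$ are out-neighbors of $v$.
Each of the others has $v\in S'_A$, and so it chooses $v$ or one of the $O(1)$ earlier neighbors of $v$.
Therefore the links at $v$ meet $O(1)$ pieces, however we group the remaining blocks.
Together with~(a), (b) and the bound on the number of hubs, this proves~(iv).

\emph{Step 5: the remaining blocks.}
If a block is disjoint from $W$, then its boundary is its set of neighbors in $I(G)$, and lies in $W$.
Call a block \emph{thin} if it is light and disjoint from $W$.
Sort the thin blocks that chose no vertex by their boundaries.
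Split each class with a common boundary into groups of $s$ blocks and at most one smaller group.
Each group is a light piece with at most $3s^3$ elements.
Every other block that chose no vertex is a connected piece of its own.
This completes the partition and proves~(i) and~(iii).

It remains to prove~(ii).
Suppose that $y$ blocks are disjoint from $W$ but not thin.
Lemma~\ref{lem:sparse}(i) gives $8ay\leq4a(y+|W|)$, so $y\leq|W|$.
Thus at most $2|W|$ blocks are not thin, and by the same lemma their boundaries have total size $O(|W|)$.

By Lemma~\ref{lem:sparse}(ii), the thin blocks have $O(|W|+1)$ distinct boundaries.
So there are $O(N/s+|W|+1)$ groups, each with a boundary of size $O(1)$.
There are at most $|W|$ pieces $U_v$.
A thin block in $U_v$ has $v$ on its boundary, so each distinct thin boundary contributes to at most $8a$ of the sets $\partial U_v$.
Altogether $\sum_U(|\partial U|+1)=O(N/s+|W|+1)$, and~\eqref{eq:W} finishes the proof.
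\end{proof}

\subsection{A Multi-Level Data Structure}\label{sec:levels}
From now on $G$ is the dynamic graph.
Let $q=2^{\lceil\sqrt{\log n\log\log n}\,\rceil}$, let $L$ be the least integer with $q^L\geq n$, and let $s_j=q^2\Lambda^{3(j-1)}$.
Then $L=O(\sqrt{\log n/\log\log n})$, so both $s_L$ and $2^{O(L)}$ are $q^{O(1)}$.
For large $n$ we have $2L\leq\log n$, and $2\Lambda\leq s_j\leq n$ for $1\leq j\leq L$.

\paragraph{Records.}
A \emph{record} $R$ describes one application of Lemma~\ref{lem:contract}.
It has a level between $1$ and $L$, an \emph{input} $U_R$, an \emph{output} $U'_R$ and a boundary $B_R$.
It is \emph{live} from its creation until it is discarded.
Let $G_0=G$, and let $G_j$ be obtained from $G_{j-1}$ by replacing the input of each live record of level $j$ with its output.
We maintain the following invariant.
\begin{quote}
The inputs of the live records $R$ of level $j$ are disjoint pieces of $G_{j-1}$, and $\partial U_R=B_R$ in $G_{j-1}$.
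\end{quote}
Each $G_j$ is a minor of $G$ with $\|G_j\|\leq\|G\|=O(n)$, so the preceding lemmas apply to it.
We store the live records, a dictionary of the edges of $G$, and the \emph{top graph} $G_L$ as a doubly linked list of elements.
Each element also keeps a stack of the live records whose input contains it, ordered by level.

An element $y\in U'_R$ is \emph{taken} by $R'$ if $R'$ is the lowest live record above the level of $R$ with $y\in U_{R'}$.
If there is no such record, then $y$ is a \emph{loose} output of $R$.
Loose outputs belong to the top graph.
An element is a loose output of at most one record, since an output element that is not fresh is also an input element.

\paragraph{Discarding records.}
If all outputs of $R$ are loose, we may \emph{discard} $R$ by replacing $U'_R$ with $U_R$ in the top graph.
The inputs of all higher records are then disjoint from $U_R\cup U'_R$, so Fact~\ref{fac:local} shows that the invariant is preserved.
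To \emph{kill} a record $R$, we recursively kill every record that takes an output of $R$, and then discard $R$.
To \emph{expose} an element $x$ of $G$, we kill all live records whose input contains $x$.

\paragraph{Building a level.}
A record is \emph{light} if its input is a light piece, and \emph{heavy} otherwise.
A light record has $O(1)$ output elements.
Our pieces come from Lemma~\ref{lem:division}, so the input of a heavy record $R$ is connected or has an anchor $v$.
By Lemma~\ref{lem:contract}(iv), we can store with $R$ a spanning tree $T_R$ of $U'_R$ rooted at a vertex, or of $U'_R\cup\{v\}$ rooted at $v$, respectively.

The \emph{residual trees} of a heavy record $R$ are obtained as follows.
Delete from $T_R$ all nodes that are not loose outputs of $R$.
If the highest node of a remaining component is an edge, attach to it its parent in $T_R$.
This parent is an end of that edge, and hence a vertex of the top graph.
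Finally, join the components that received the same parent.
The residual trees of $R$ are disjoint, are rooted at vertices, and cover the loose outputs of $R$.
All their non-root nodes are loose outputs of $R$.

The procedure $\op{build}(j)$ is called when there is no live record of level at least $j$, so that the top graph is $G_{j-1}$.
It collects the residual trees of all heavy records that have a loose output, and applies Lemma~\ref{lem:division} to them with $s=s_j$.
Then it contracts each piece and stores the contraction as a record of level $j$.

\begin{lemma}\label{lem:build}
The residual trees used by $\op{build}(j)$ form an $s_j$-system.
The procedure takes $\|G_{j-1}\|\cdot q^{O(1)}$ expected time, and afterwards $\|G_j\|\leq\|G_{j-1}\|/(2q)+q$.
\end{lemma}
\begin{proof}
If $R$ has level $i<j$, then $T_R$ has $O(\Lambda^2s_i)\leq s_j$ nodes, by Lemmas~\ref{lem:contract}(iii) and~\ref{lem:division}(i).
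An element is a non-root node of at most one residual tree, since it is a loose output of at most one record.
On each level, a vertex belongs to at most one output and is the anchor of at most one piece.
So it belongs to at most $2L\leq\log n$ residual trees.
The time bound follows from Lemmas~\ref{lem:contract} and~\ref{lem:division}.
They also give $\|G_j\|=O(\Lambda^2\|G_{j-1}\|/q^2+1)$, which implies the last claim for large $n$.
\end{proof}

\paragraph{The operations.}
The operation $\op{init}$ calls $\op{build}(1),\dots,\op{build}(L)$.

To insert or delete an edge $uv$, we expose $u$, $v$ and, for a deletion, the edge itself.
Then we make the change in $G$ and in the top graph.
None of these elements belongs to the input of a live record.
So no boundary changes, and the invariant is preserved.

To answer $\op{minor}(H,X)$, we expose all vertices of $X$.
We apply Lemma~\ref{lem:table} to the top graph with $B=X$, and obtain a graph $M$ of constant size.
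We test by brute force whether $H$ is an $X$-minor of $M$.

After the $t$-th operation of any kind, let $j\geq1$ be the least level such that $q^{L-j}$ divides $t$.
We discard all live records of levels $L,L-1,\dots,j$, in this order, and call $\op{build}(j),\dots,\op{build}(L)$.
Thus each level $i$ is rebuilt once every $q^{L-i}$ operations, on a schedule that does not depend on the random bits.

\begin{lemma}\label{lem:correct}
Every query is answered correctly.
\end{lemma}
\begin{proof}
Once $X$ is exposed, a vertex of $X$ can occur in the graph $G_{j-1}\langle U_R\rangle$ of a live record only as a vertex of $B_R$.
By Lemma~\ref{lem:contract}(i) and Fact~\ref{fac:faithful}, the top graph is a faithful $X$-minor of $G$, and hence so is $M$.
The graph $H$ is $K_h$-minor-free, as $k<h$.
Attach the cliques of Lemma~\ref{lem:gadget} to $X$.
Then $H^*$ has at most $k+k(h+2k)=d$ vertices, so it is a minor of $G^*$ exactly when it is a minor of $M^*$.
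By Lemma~\ref{lem:gadget}, $H$ is an $X$-minor of $G$ exactly when it is an $X$-minor of $M$.
\end{proof}

\begin{lemma}\label{lem:time}
For any fixed sequence of $t$ operations, the expected total time, including $\op{init}$, is $(n+t)\,q^{O(1)}$.
\end{lemma}

We prove this lemma in Section~\ref{sec:time}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Lemmas~\ref{lem:correct} and~\ref{lem:time}, and recall that $q^{O(1)}=\tb$.
\end{proof}

\subsection{Running Time Analysis}\label{sec:time}
The main step is to bound the cascade caused by one exposure.
A killed record returns its input to the top graph, so a heavy record may have several residual trees.
We control their number by counting breaks.

\begin{lemma}\label{lem:cascade}
Fix a sequence of operations, one of these operations, and an element $x$ that it exposes.
The expected number of records killed by this exposure is $2^{O(L)}$.
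\end{lemma}
\begin{proof}
For each level, call its last build before the given operation \emph{current}.
The current builds take place at fixed times and in increasing order of level.
From the current build of level $j$ on, all live records of level at most $j$ come from current builds.
We consider only records created by current builds, whether or not they are still live.

Call such a record \emph{reached} if, at its creation, its input contained $x$ or a loose output of a reached record.
If $R'$ takes an output of $R$, it has done so since its creation, because a record is never discarded while one of its outputs is taken.
Hence all records killed by the exposure of $x$ are reached.

For a heavy record $R$, we \emph{mark} the root of $T_R$ when $R$ is created.
We also mark a node of $T_R$ when it becomes a break of a residual tree of $R$ in a current build.
We claim that, at the start of a current build, a live record $R$ has at most as many residual trees as marked nodes.

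Let $u$ be an unmarked node of $T_R$ and let $u'$ be a child of $u$.
Then $u$ and $u'$ are either both loose or both taken by the same record.
This holds when $R$ is created, and it is preserved when a record is discarded.
If both are loose at a current build, then they lie in the same residual tree, and they go to the same piece because $u$ is not a break.
So every node that is not loose but has a loose child is marked.
Apart from a residual tree that contains a loose root, each residual tree arises from such a node.
Each such node gives only one tree, since the components below a vertex are joined and an edge has at most one child.
This proves the claim.

Consider the moment just after the current build of level $j$.
Let $\Psi_j$ be one plus the following sum over the reached records of level at most $j$: a light record contributes $1+|U'_R|$, and a heavy record contributes its number of marked nodes.
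Put $\Psi_0=1$.

Condition on the entire history before the current build of level $j+1$.
By the claim, $x$ and all loose outputs of live reached records are covered by at most $\Psi_j$ residual trees and single elements.
A single element lies in at most one piece.
By Lemma~\ref{lem:division}(iv), each of the trees meets $O(1)$ pieces and acquires $O(1)$ breaks in expectation.
Each new reached record contributes $O(1)$.
Hence $\mathbb{E}[\Psi_{j+1}]=O(\mathbb{E}[\Psi_j])$.
The number of reached records is at most $\Psi_L$, whose expectation is $2^{O(L)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:time}]
An operation exposes $O(1)$ elements, and every input has $O(s_L^3)$ elements.
By Lemma~\ref{lem:cascade}, there is a number $\Delta=q^{O(1)}$ such that each operation, before the rebuilding that follows it, increases each $\|G_j\|$ by at most $\Delta$ in expectation.
We may assume that $\Delta\geq q\geq a+1$.

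We show by induction on $j$ that, at every point of the sequence where level $j$ has been built,
\begin{equation}\label{eq:size}
\mathbb{E}\|G_j\|\leq4\Delta q^{L-j}.
\end{equation}
For $j=0$ this follows from $\|G\|\leq(a+1)n$.
For $j\geq1$, Lemma~\ref{lem:build} gives $\mathbb{E}\|G_j\|\leq2\Delta q^{L-j}+q$ right after a build of level $j$.
Builds of higher levels do not change $G_j$.
The at most $q^{L-j}$ operations before the next build of level $j$ add at most $\Delta q^{L-j}$ in expectation.
This proves~\eqref{eq:size}.

The operation $\op{init}$ takes $nq^{O(1)}$ expected time.
By~\eqref{eq:size} and Lemma~\ref{lem:build}, each later build of level $j$ takes $q^{L-j}\cdot q^{O(1)}$ expected time.
There are at most $t/q^{L-j}$ of them, so all later builds take $tq^{O(1)}$ expected time.
The time spent on killing or discarding a record is charged to its creation, at the cost of a factor $O(L)$.
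What remains is $O(\log n)$ time per update and $O((\|G_L\|+1)\log n)$ time per query.
By~\eqref{eq:size}, the latter is $q^{O(1)}$ in expectation.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AST90} N.~Alon, P.~Seymour, and R.~Thomas. A separator theorem for nonplanar graphs. \emph{J. Amer. Math. Soc.}, 3(4), 1990.
\bibitem{BST23} J.~Baste, I.~Sau, and D.~M. Thilikos. Hitting minors on bounded treewidth graphs. IV. An optimal algorithm. \emph{SIAM J. Comput.}, 52(4), 2023. arXiv:1907.04442.
\bibitem{BS80} J.~L. Bentley and J.~B. Saxe. Decomposable searching problems I: Static-to-dynamic transformation. \emph{J. Algorithms}, 1(4), 1980.
\bibitem{BLR10} P.~Biswal, J.~R. Lee, and S.~Rao. Eigenvalue bounds, spectral partitioning, and metrical deformations via flows. \emph{J. ACM}, 57(3), 2010.
\bibitem{BKLLM26} \'E.~Bonnet, T.~Korhonen, H.~Le, J.~Li, and T.~Masa\v{r}\'{\i}k. Separator theorem for minor-free graphs in linear time. 2026.
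\bibitem{CGHPS20} L.~Chen, G.~Goranci, M.~Henzinger, R.~Peng, and T.~Saranurak. Fast dynamic cuts, distances and effective resistances via vertex sparsifiers. In \emph{FOCS}, 2020.
\bibitem{EGIS96} D.~Eppstein, Z.~Galil, G.~F. Italiano, and T.~H. Spencer. Separator based sparsification I: Planarity testing and minimum spanning trees. \emph{J. Comput. Syst. Sci.}, 52(1), 1996.
\bibitem{FLST10} F.~V. Fomin, D.~Lokshtanov, S.~Saurabh, and D.~M. Thilikos. Bidimensionality and kernels. In \emph{SODA}, 2010.
\bibitem{Fre87} G.~N. Frederickson. Fast algorithms for shortest paths in planar graphs, with applications. \emph{SIAM J. Comput.}, 16(6), 1987.
\bibitem{GIS99} Z.~Galil, G.~F. Italiano, and N.~Sarnak. Fully dynamic planarity testing with applications. \emph{J. ACM}, 46(1), 1999.
\bibitem{GKS17} M.~Grohe, S.~Kreutzer, and S.~Siebertz. Deciding first-order properties of nowhere dense graphs. \emph{J. ACM}, 64(3), 2017.
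\bibitem{HIKLRS17} J.~Holm, G.~F. Italiano, A.~Karczmarz, J.~{\L}\k{a}cki, E.~Rotenberg, and P.~Sankowski. Contracting a planar graph efficiently. In \emph{ESA}, 2017. arXiv:1706.10228.
\bibitem{HR20} J.~Holm and E.~Rotenberg. Fully-dynamic planarity testing in polylogarithmic time. In \emph{STOC}, 2020.
\bibitem{JS21} W.~Jin and X.~Sun. Fully dynamic $s$-$t$ edge connectivity in subpolynomial time. In \emph{FOCS}, 2021.
\bibitem{KKR12} K.~Kawarabayashi, Y.~Kobayashi, and B.~Reed. The disjoint paths problem in quadratic time. \emph{J. Combin. Theory Ser. B}, 102(2), 2012.
\bibitem{Kor25} T.~Korhonen. Dynamic treewidth in logarithmic time. In \emph{FOCS}, 2025.
\bibitem{KMNPS23} T.~Korhonen, K.~Majewski, W.~Nadara, M.~Pilipczuk, and M.~Soko{\l}owski. Dynamic treewidth. In \emph{FOCS}, 2023.
\bibitem{KPS24} T.~Korhonen, M.~Pilipczuk, and G.~Stamoulis. Minor containment and disjoint paths in almost-linear time. In \emph{FOCS}, 2024. arXiv:2404.03958.
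\bibitem{Lee17} J.~R. Lee. Separators in region intersection graphs. In \emph{ITCS}, 2017.
\bibitem{LR99} T.~Leighton and S.~Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. \emph{J. ACM}, 46(6), 1999.
\bibitem{Mad67} W.~Mader. Homomorphieeigenschaften und mittlere Kantendichte von Graphen. \emph{Math. Ann.}, 174, 1967.
\bibitem{Mat14} J.~Matou\v{s}ek. Near-optimal separators in string graphs. \emph{Combin. Probab. Comput.}, 23(1), 2014.
\bibitem{PD06} M.~P\u{a}tra\c{s}cu and E.~D. Demaine. Logarithmic lower bounds in the cell-probe model. \emph{SIAM J. Comput.}, 35(4), 2006.
\bibitem{Rac08} H.~R\"acke. Optimal hierarchical decompositions for congestion minimization in networks. In \emph{STOC}, 2008.
\bibitem{RS95} N.~Robertson and P.~D. Seymour. Graph minors. XIII. The disjoint paths problem. \emph{J. Combin. Theory Ser. B}, 63(1), 1995.
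\bibitem{RS04} N.~Robertson and P.~D. Seymour. Graph minors. XX. Wagner's conjecture. \emph{J. Combin. Theory Ser. B}, 92(2), 2004.
\end{thebibliography}

\appendix
\section{Omitted Proofs}\label{app:omitted}

\begin{proof}[Proof of Lemma~\ref{lem:gadget}]
The forward implication is clear.
Conversely, let $\eta$ be a model of $H^*$ in $P^*$.
Let $C_i$ and $C'_i$ be the cliques added at $b_i$ in $H^*$ and in $P^*$, respectively.
Both have $h+t+i$ vertices.

Since $C_i$ is $2$-connected, its branch sets restrict to a model of $C_i$ in one biconnected component of $P^*$.
As $P$ is $K_h$-minor-free, this component is $C'_j$ for some $j\geq i$.
The cliques $C_i$ are disjoint, and any two of them together have more vertices than $C'_j$.
So the map $i\mapsto j$ is injective, and hence it is the identity.
Thus each branch set of $C_i$ contains exactly one vertex of $C'_i$.
Those that do not contain $b_i$ are singletons with no neighbors outside $C'_i$.

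If $b_i$ has a neighbor in $H$, it follows that $b_i\in\eta(b_i)$.
Otherwise we can ensure this by permuting the branch sets of $C_i$.
The branch sets of the vertices of $H$ now avoid all added vertices of $P^*$, so they form the required model in $P$.
\end{proof}

For Lemma~\ref{lem:linear} we use the following irrelevant vertex theorem.

\begin{lemma}[\cite{BST23}]\label{lem:irrelevant}
There is a constant $\alpha$ such that if $P$ is $K_h$-minor-free, $B\subseteq V(P)$, and the treewidth of $P$ exceeds $\alpha\sqrt{|B|+1}$, then $P-v$ is a faithful $B$-minor of $P$ for some $v\notin B$.
\end{lemma}

This statement combines two results of~\cite{BST23}.
First, if $B$ affects every homogeneous flat wall of a prescribed height, then the treewidth is $O(\sqrt{|B|+1})$.
Second, a wall of this kind that is not affected by $B$ contains a vertex that is irrelevant for every graph glued along $B$ (Theorem~23 of the arXiv version).\footnote{In~\cite{BST23}, the glued graph adds no edges between boundary vertices. To allow such edges, add three universal vertices to $P$, to $Q$ and to the sought minor, and include them in $B$. This does not change whether the minor is present, and it increases $h$ and $d$ by three. The sought minor now has minimum degree at least $3$, so the offending edges of $Q$ can be subdivided.}

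\begin{proof}[Proof of Lemma~\ref{lem:linear}]
We use the splitting argument of~\cite{BST23,FLST10}.
Call $(P,B)$ \emph{irreducible} if $P$ is simple and $K_h$-minor-free and has no faithful $B$-minor with fewer vertices.
For real $t\geq0$, let $g(t)$ be the supremum of $|V(P)|$ over the irreducible pairs with $|B|\leq t$.
By Fact~\ref{fac:faithful}(i), it suffices to show that $g(t)=O(t+1)$.

We first show that $g(t)$ is finite.
Otherwise there are irreducible pairs $(P_1,B),(P_2,B),\dots$ with the same $B$ and strictly increasing numbers of vertices.
Passing to a subsequence, we may assume that all $P_i$ have the same $B$-minors with at most $|B|+d$ vertices.
Every infinite sequence of graphs contains a graph that is a minor of a later one~\cite{RS04}.
So $P_i^*$ is a minor of $P_j^*$ for some $i<j$, and by Lemma~\ref{lem:gadget}, $P_i$ is a $B$-minor of $P_j$.
We obtain a contradiction by showing that it is faithful.

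Take a model in $P_j\cup Q$ of a graph $H$ with at most $d$ vertices.
Consider the components of the subgraphs of $P_j$ induced by the individual branch sets.
A component that avoids $B$ is a whole branch set, so there are at most $d$ of these.
Split each other component into connected sets that contain exactly one vertex of $B$, and add the unused vertices of $B$ as singletons.
Contract all these sets and delete the rest of $P_j$.
This gives a $B$-minor $M$ of $P_j$ with at most $|B|+d$ vertices such that $H$ is a minor of $M\cup Q$.
Since $M$ is also a $B$-minor of $P_i$, the graph $H$ is a minor of $P_i\cup Q$.

Now let $(P,B)$ be irreducible, with $|B|\leq t$ and $t\geq1$.
By Lemma~\ref{lem:irrelevant}, $P$ has treewidth $O(\sqrt t)$.
Hence, for a constant $\beta$, it is a union of two edge-disjoint subgraphs that share at most $\beta\sqrt t$ vertices, and each of them contains at most $2t/3$ unshared vertices of $B$.
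Give each subgraph the boundary formed by the shared vertices and its vertices of $B$.
By Fact~\ref{fac:faithful}(iii), both resulting pairs are irreducible.
Since $g$ is nondecreasing,
\[g(t)\leq g(t_1+\beta\sqrt t)+g(t_2+\beta\sqrt t)\]
for some $t_1,t_2\in[t/3,2t/3]$ with $t_1+t_2=t$.

Choose $t_0$ so that $t-6\beta\sqrt t\geq1$ for all $t\geq t_0/3$.
We claim that $g(t)\leq g(t_0)(t-6\beta\sqrt t)$ for all $t\geq t_0/3$.
This is clear for $t\leq t_0$.
For larger $t$, both arguments in the recurrence lie in $[t_0/3,5t/6]$, and $\sqrt{t_1}+\sqrt{t_2}\geq\frac43\sqrt t$.
So by induction
\[g(t)\leq g(t_0)\bigl(t+2\beta\sqrt t-8\beta\sqrt t\bigr)=g(t_0)\bigl(t-6\beta\sqrt t\bigr).\qedhere\]
\end{proof}

\end{document}
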